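\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbf C}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bk}{\mathbf k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Si}{\Sigma}
\newcommand{\p}{\partial}

\begin{document}
\title[Stable singularities]{Stable singularities of mean curvature flow
via the Lawson--Osserman cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

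\begin{abstract}
In every codimension at least three we find an open set of smooth entire
graphs over $\R^4$ whose mean curvature flow keeps slope below $9+\epsilon$
and yet becomes singular in finite time. The tangent flow is the
Lawson--Osserman cone and the curvature grows like $(T-t)^{-2/3}$. No symmetry
is assumed, and the same singularity occurs for an open set of closed embedded
submanifolds. So in higher codimension a minimal cone can be a singularity
model that no small perturbation of the initial data removes.
\end{abstract}
\maketitle

\section{Introduction}

Let the graph of a map $f:\R^n\to\R^m$ move by its mean curvature, and call
$\Delta_f=\det(I+Df^TDf)^{1/2}$ its slope. When $m=1$, Ecker and Huisken
\cite{EH1}\cite{EH2} showed that the slope controls the curvature and that the
flow is smooth for all time. Closed hypersurfaces do become singular, but
spheres and cylinders are expected to be the only singularities that survive a
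perturbation of the initial data. This picture rests on the work of Colding and
Minicozzi \cite{CM1}; see also \cite{CCMS}, and \cite{Z} for the instability of
minimal cones.

In higher codimension long time existence is known under restrictions on the
Gauss image \cite{W}\cite{TW}. Xin and Yang \cite{XY} proved that the condition
$\Delta_f<2$ is preserved and that it yields the interior estimates of
\cite{EH2}. For minimal graphs the Bernstein theorem holds when
$\sup\Delta_f<3$ \cite{JXY}. On the other side stand the singular minimal graph
of Lawson and Osserman \cite{LO}, a cone of slope $9$, and the smooth minimal
graphs of Ding and Yuan \cite{DY} asymptotic to it. These static examples rule
out a uniform curvature estimate. They do not say whether a smooth flow runs
into the cone, nor whether it could be steered away. The last question belongs
to the problem of finding the generic singularities in higher codimension
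\cite{CM2}.

We show that the Lawson--Osserman cone is a stable singularity of the flow. For
$n=4$ and $m\ge3$ we give an explicit open set of initial data, with no
symmetry or special structure, such that the slope never exceeds $9+\epsilon$,
the curvature blows up at one point at the rate $(T-t)^{-2/3}$, and the tangent
flow is the cone with multiplicity one. The argument is local. Every closed
embedded $4$-manifold in $\R^{4+m}$ can be moved, inside an arbitrarily small
ball, into an open set of submanifolds with this singularity. To our knowledge
this is the first singularity model of an embedded flow, other than a sphere or
a cylinder, that is shown to persist under all small perturbations.

Flows that converge to a minimal cone were first built by Vel\'azquez \cite{V},
by imposing a symmetry and adjusting finitely many parameters. For related
singularities within the Lagrangian class see \cite{N}\cite{SS}\cite{Sz}. What
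is special here is one exponent. The lowest Jacobi field of the cone grows like
$s^\gamma$ with $\gamma=-\frac12$, where $s$ is the distance to the vertex. The
deformation $s^{\gamma+2}$ that drives the collapse then vanishes to higher
order than the cone. For a non-flat stable hypercone $\gamma<-1$, and it does
not.

The low spectrum of the cone was found by Ding and Zhang \cite{DZ}. We compute
the Jacobi operator along the whole Ding--Yuan graph and show that this graph is
stable and nondegenerate (Theorem \ref{t:jac}). We then estimate the velocity of
the flow, which solves a linear system, and recover the shape of each time slice
from an elliptic estimate. Obtaining weighted bounds from Liouville theorems by
blow-up is a method taken from \cite{BK}\cite{St}, and comparing a submanifold
at all scales with the smoothings of a cone follows \cite{ES}. Our weight is
critical, and we treat it by reducing one average of the velocity to the heat
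equation of $\R^3$. This confines the flow near the Ding--Yuan graphs (Theorem
\ref{t:conf}) and leads to the main results (Theorem \ref{t:main}, Corollary
\ref{c:graph} and Corollary \ref{c:closed}).

\section{Jacobi fields on the Ding--Yuan graph}

Fix $m\ge3$. Identify $\R^4$ with the quaternions and $\R^3\subset\R^m$ with the
imaginary quaternions. Let $\eta(x)=x\bi\bar x$ be the Hopf map, and consider
the graph of
$$x\mapsto\psi(r)\,r^{-2}\eta(x),\qquad r=|x|,\quad \psi(0)=0.$$
Let $s$ be arclength on the curve $(r,\psi)$, measured from the origin, and let
$'=d/ds$. Define $\theta$, $\beta$ and $r_*$ by
$$r'=\cos\theta,\quad\psi'=\sin\theta,\qquad r=r_*\cos\beta,\quad
2\psi=r_*\sin\beta.$$
The slope is $\sec\theta\sec^2\beta$.

For a unit quaternion $q$ write $[a,b]=(qa,\,qb\bar q)\in\R^7$ and
$\bar q\,dq=\om=\om_1\bi+\om_2\bj+\om_3\bk$. Then
$d[a,b]=[da+\om a,\ db+\om b-b\om]$, and the position vector of the graph is
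$X=[r,\psi\bi]$. We use the orthonormal frame
\begin{gather*}
e_0=[\cos\theta,\sin\theta\,\bi],\qquad e_1=[\bi,0],\\
e_2=[\cos\beta\,\bj,-\sin\beta\,\bk],\qquad
e_3=[\cos\beta\,\bk,\sin\beta\,\bj],\\
\nu_0=[-\sin\theta,\cos\theta\,\bi],\quad
\nu_2=[-\sin\beta\,\bj,-\cos\beta\,\bk],\quad
\nu_3=[-\sin\beta\,\bk,\cos\beta\,\bj],
\end{gather*}
in which $dX=ds\,e_0+r\om_1e_1+r_*(\om_2e_2+\om_3e_3)$. Put
\begin{gather*}
A=2\cos\theta\cos\beta+\sin\theta\sin\beta,\qquad
P=2\cos\theta\sin\beta-\sin\theta\cos\beta,\\
N=r_*\beta'=2\sin\theta\cos\beta-\cos\theta\sin\beta,\qquad S=\sin^2\beta,
\end{gather*}
so that $A^2+N^2=4-3S$. Differentiation gives
\begin{equation}\label{e:frame}
\begin{aligned}
d\nu_0={}&-\theta'ds\,e_0-\sin\theta\,\om_1e_1+P(\om_2e_2+\om_3e_3)
+A(\om_2\nu_2+\om_3\nu_3),\\
d\nu_2={}&-\beta'ds\,e_2-N\om_2e_0+\sin\beta\,(\om_3e_1+\cos\beta\,\om_1e_3)\\
&-A\om_2\nu_0+(2-S)\om_1\nu_3,\\
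d\nu_3={}&-\beta'ds\,e_3-N\om_3e_0-\sin\beta\,(\om_2e_1+\cos\beta\,\om_1e_2)\\
&-A\om_3\nu_0-(2-S)\om_1\nu_2.
\end{aligned}
\end{equation}
Hence the graph is minimal exactly when $r_*\theta'=2P-\sin\theta/\cos\beta$. In
the variables $\xi=\tan^2\beta$ and $z=\tan\theta/\tan\beta$, with a dot for
$r\,d/dr$, this reads
\begin{equation}\label{e:ode}
\dot\xi=2\xi(2z-1),\qquad
\dot z=\frac{1+z^2\xi}{1+\xi}\big(4-z(3+\xi)\big)-z(2z-1).
\end{equation}
The rest point $(5,\frac12)$ is the Lawson--Osserman cone $\bC$, the graph of
$F_0=\frac{\sqrt5}2\eta/r$. On $\bC$ we have $\cos\theta=\frac23$,
$r_*^2=\frac83s^2$, $A^2=\frac32$, $S=\frac56$ and $N=0$.

The graph below and its rate of decay are due to Ding and Yuan. We include a
proof because we need \eqref{e:tri}.

\begin{pro}[\cite{DY}]\label{p:DY}
There is an analytic map $F=\psi r^{-2}\eta$ on $\R^4$ with minimal graph $\Si$
and $D^2F(0)\ne0$ such that, for $r>0$,
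\begin{equation}\label{e:tri}
0<\xi<5,\qquad\tfrac12<z<1-\tfrac\xi{10}.
\end{equation}
Moreover $\Delta_F<9$, $D^j(F-F_0)=O(r^{-1/2-j})$ at infinity, and
$X^\perp=-\phi\,\nu_0$, where $\phi>0$ for $s>0$ and $s^{1/2}\phi\to c_1>0$ as
$s\to\infty$.
\end{pro}

\begin{proof}
The point $(0,1)$ is a saddle of \eqref{e:ode}. Its unstable curve is analytic,
has the form $z=1-\xi/8+O(\xi^2)$, and so enters the triangle \eqref{e:tri}.
Along it $\xi$ is an analytic function of $r^2$ with a simple zero. Thus
$\psi r^{-2}=\sqrt\xi/2r$ is positive and analytic in $r^2$.

On the lower side of the triangle $\dot z>0$. On the upper side
$$\dot z+\frac{\dot\xi}{10}=\frac{5-\xi}{10}
\Big(\frac{1+z^2\xi}{1+\xi}(2-\xi)-2+\frac35\xi\Big)<0,$$
because the quotient in the bracket lies in $[\frac38,1]$. So the orbit stays in
the triangle. As $\xi$ increases, the orbit tends to $(5,\frac12)$. This is a
node with eigenvalues $-\frac32$ and $-\frac52$, whose eigendirections have
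$dz/d\xi=-\frac3{40}$ and $-\frac18$. The second misses the triangle. Therefore
$5-\xi$ and $z-\frac12$ are asymptotic to positive multiples of $r^{-3/2}$. This
gives the behaviour of $F-F_0$ and of $\phi=r\cos\theta\sqrt\xi\,(z-\frac12)$.
Finally $\Delta_F^2\le(1+\xi)^2(1+\xi(1-\xi/10)^2)$, and the right side
increases to $81$ on $[0,5]$.
\end{proof}

By \eqref{e:frame} the second fundamental form $B$ of $\Si$ vanishes nowhere, so
$|B|$ is comparable to $(1+s)^{-1}$. We scale $\Si$ so that $\max|B|=1$, and we
write $F_\la(x)=\la F(x/\la)$.

Let $J$ be the Jacobi operator of $\Si$ or $\bC$, with quadratic form
$$Q(V)=-\int\langle JV,V\rangle=\int|\nabla^\perp V|^2-|\langle B,V\rangle|^2.$$
We separate variables. Let $E_1,E_2,E_3$ be the vector fields on $S^3$ dual to
the $\om_j$, and $E_\pm=E_2\pm\sqrt{-1}E_3$. Under these fields the complex
spherical harmonics of degree $k$ split into $k+1$ irreducible spaces. Each has
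an orthonormal basis $Y_l$, $l=-k,-k+2,\dots,k$, with
$$E_1Y_l=\sqrt{-1}\,lY_l,\qquad -(E_2^2+E_3^2)Y_l=(K-l^2)Y_l,\qquad K=k(k+2).$$
Up to a phase, $E_\pm Y_l=\alpha_\pm Y_{l\mp2}$, where
$\alpha_\pm=(K-l^2\pm2l)^{1/2}$.

Write a complexified normal field in $\R^7$ as $V=a\nu_0+b_2\nu_2+b_3\nu_3$, and
set $b_\pm=(b_2\pm\sqrt{-1}b_3)/\sqrt2$. By \eqref{e:frame}, after integration
by parts on $S^3$, the density $|\nabla^\perp V|^2$ may be replaced by
\begin{multline*}
|a'|^2+\sum_\pm|b_\pm'|^2
+r^{-2}\Big(|E_1a|^2+\sum_\pm|E_1b_\pm\pm\sqrt{-1}(2-S)b_\pm|^2\Big)\\
+r_*^{-2}\Big(\sum_{j=2,3}\big(|E_ja|^2+\sum_\pm|E_jb_\pm|^2\big)+2A^2|a|^2\\
+\sum_\pm\big(A^2|b_\pm|^2-2\sqrt2A\operatorname{Re}\bar b_\pm E_\pm a\big)\Big).
\end{multline*}
The three forms $\langle B,\nu_j\rangle$ are mutually orthogonal, and
$r_*^2|\langle B,\nu_j\rangle|^2=2N^2+2S$ for $j=2,3$.

The \emph{mode} $(k,l)$, $|l|\le k+2$, consists of the fields with
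$a=v_0(s)Y_l$ and $b_\pm=v_\pm(s)Y_{l\mp2}$. A component is omitted when its
index is out of range, and the phases are absorbed into $v_\pm$. The modes are
orthogonal for $Q$, and on each of them
$$Q=\int\big(|v'|^2+r_*^{-2}\langle\cM v,v\rangle\big)\,rr_*^2\,ds,$$
where $\cM$ is the real symmetric matrix with
\begin{equation}\label{e:M}
\begin{gathered}
\cM_{00}=K+\xi l^2+U,\qquad\cM_{0\pm}=-\sqrt2A\alpha_\pm,\qquad\cM_{+-}=0,\\
\cM_{\pm\pm}=K\pm4l+\xi(l\mp1)^2-6S-3N^2,\\
U=2A^2-\Big(2P-\frac{\sin\theta}{\cos\beta}\Big)^2
-\frac{\sin^2\theta}{\cos^2\beta}-2P^2.
\end{gathered}
\end{equation}
Each of the $m-3$ constant normal directions adds scalar modes with
$\cM=K+\xi l^2$, $|l|\le k$.

\begin{lem}\label{l:pos}
On $\Si\setminus\{0\}$ the matrix \eqref{e:M} is positive definite in every mode
other than $(0,0)$, $(1,\pm1)$ and $(2,0)$.
\end{lem}

\begin{proof}
We first show that $U+\xi>1$. Substitution gives
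$$(1+\xi)(1+z^2\xi)(U+\xi-1)
=7-24\xi+\xi^2+z\xi(40+8\xi)-z^2\xi(13+6\xi+\xi^2).$$
This is concave in $z$. At $z=\frac12$ and at $z=1-\xi/10$ it equals
$$\tfrac14\big(28-29\xi+(14-\xi)\xi^2\big)\quad\text{and}\quad
7+3\xi+\tfrac{\xi^2}{100}\big(160-73\xi+(14-\xi)\xi^2\big).$$
Replacing $14-\xi$ by its lower bound $9$ turns both brackets into quadratics
without real roots. The claim follows from \eqref{e:tri}.

Next, $N=(2z-1)\cos\theta\sin\beta$, so $N^2\le S<\frac56$. By symmetry we take
$l\ge0$. If $l=k+2$, only $v_+$ is present and $\cM_{++}\ge8-9S>0$. In the other
modes under consideration $K\pm4l\ge9$ whenever $v_\pm$ is present. Since
$6S+3N^2\le\frac94(3S+N^2)=9(1-A^2/4)$,$$\cM_{\pm\pm}\ge\tfrac14A^2(K\pm4l)>0.$$
So it is enough to check that
$$K+\xi l^2+U>\sum\frac{8(K-l^2\pm2l)}{K\pm4l},$$
the sum being over the components that are present. If $l=k\ge2$, the right side
is at most $8$ and the left side exceeds $9$. If $k\ge4$, the right side is less
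than $17$ and the left side exceeds $20$. For $(k,l)=(3,1)$ the right side is
$\frac{128}{19}+\frac{96}{11}<16$ and the left side exceeds $16$.
\end{proof}

On $\bC$ the matrices are constant and
$J=\p_s^2+3s^{-1}\p_s-\frac38s^{-2}\cM$. An eigenvalue $\mu$ of $\cM$ gives
Jacobi fields $s^\gamma v$ for the two \emph{exponents} that solve
$\gamma(\gamma+2)=\frac38\mu$. For $m=3$ the first three eigenvalues and their
multiplicities are in \cite[Theorem 1.1]{DZ}.

\begin{lem}\label{l:exp}
All exponents are real. Those in $(-\frac32,\frac54]$ are $-\frac12$, $0$ and
$1$, with multiplicities $1$, $7+(m-3)$ and $17+7(m-3)$. The first belongs to
the field $s^{-1/2}\nu_0$.
\end{lem}

\begin{proof}
Let $\tau=K+5l^2$. On $\bC$ we have $\cM_{00}=\tau-2$,
$\cM_{\pm\pm}=\tau\mp6l$ and $\cM_{0\pm}=-\sqrt3\alpha_\pm$. For $|l|\le k$ the
eigenvalues are therefore
$$\tau-1-\sqrt{1+6\tau},\qquad\tau,\qquad\tau-1+\sqrt{1+6\tau},$$
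where the third is omitted if $|l|=k$ and the last two are omitted if $k=0$. The
values of $\tau$ below $24$ are $0$, $8$ and $20$, with multiplicities $1$, $7$
and $8$. For $|l|=k+2$ the only eigenvalue is $6k^2+16k+8$. A scalar mode has
the eigenvalue $\tau$. So we find $\mu=-2,0,8$ with the stated multiplicities.
Every other eigenvalue is at least $23-\sqrt{145}>\frac{65}6$, and
$\mu=\frac{65}6$ corresponds to $\gamma=\frac54$.
\end{proof}

\begin{thm}\label{t:jac}
The graph $\Si\subset\R^{4+m}$ is stable. A Jacobi field on $\Si$ that is
$O(s^{5/4})$ at infinity is the normal part of an infinitesimal similarity of
$\R^{4+m}$. If it is $O(s^{-1/2})$, it is a multiple of $X^\perp$.
\end{thm}

\begin{proof}
In the modes left out of Lemma \ref{l:pos} there is a Jacobi field $Z$ with
positive components. For $(0,0)$ take $Z_0=\phi$. The normal part of a constant
vector $(e,0)$ has $a=\sin\theta\,Y$ and $b_j=\sin\beta\,E_jY$, with
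$Y=-\langle q,e\rangle$. That of $(0,e)$ has $a=\cos\theta\,Y$ and
$b_j=\frac12\cos\beta\,E_jY$, with $Y=\langle\eta(q),e\rangle$. These give
$(Z_0,Z_\pm)=(\sin\theta,\sqrt2\sin\beta)$ in the modes $(1,\pm1)$, and
$Z_0=\cos\theta$, $Z_+=Z_-=\cos\beta$ in the mode $(2,0)$. In the constant
scalar modes take $Z_0=1$. For $v$ supported in $0<s<\infty$, integration by
parts gives
$$Q=\int\Big(\sum_jZ_j^2\Big|\Big(\frac{v_j}{Z_j}\Big)'\Big|^2
+\sum_\pm\frac{|\cM_{0\pm}|Z_0Z_\pm}{r_*^2}
\Big|\frac{v_0}{Z_0}-\frac{v_\pm}{Z_\pm}\Big|^2\Big)rr_*^2\,ds.$$
In all other modes $\cM>0$. A point has capacity zero, so $\Si$ is stable.

Let $v$ be one mode of a smooth Jacobi field, and suppose that $v=O(s^{-3/2})$.
For the usual cut-off functions $\chi$ at $0$ and $\infty$ we have
$Q(\chi v)=\int\chi'^2|v|^2rr_*^2\,ds\to0$. Hence $v$ is zero or a multiple of
$Z$. As $Z$ decays more slowly, $v=0$.

In the variable $\log s$ the Jacobi equation of a mode is a first order system.
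Its matrix differs from a constant diagonalizable one, that of the cone, by an
integrable term. By Levinson's theorem it has a basis of solutions asymptotic to
the homogeneous Jacobi fields of $\bC$. With the previous paragraph and Lemma
\ref{l:exp}, this shows that the Jacobi fields of order $s^{-1/2}$ and $s^{5/4}$
form spaces of dimension at most $1$ and $25+8(m-3)$.

It remains to count the similarities. A similarity of $\R^7$ that preserves
$\Si$ preserves $\max|B|$, so it is an isometry. It fixes the circumcentre of
the set where $|B|=1$, which is the origin by symmetry. Then it preserves
$T_0\Si=\R^4$ and $D^2F(0)$, a multiple of $\eta$. So it is determined by its
action on $\R^4$, where it permutes the Hopf circles. The group of such maps has
dimension at most $\dim U(2)=4$. Thus the similarities of $\R^7$ give $29-4=25$
independent Jacobi fields. Each further normal direction gives $8$ more, the
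affine functions on $\R^7$.
\end{proof}

\begin{rem}\label{r:stab}
A rotation close to the identity that preserves $\bC$ also preserves $\Si$.
Indeed, an infinitesimal rotation tangent to $\bC$ has normal part $O(s^{-1/2})$
on $\Si$. This is a multiple of $X^\perp$, and the multiple is zero because only
isometries preserve $\Si$.
\end{rem}

\section{Evolution equations}

Up to tangential motion, the graphs $M_t$ of $f(\cdot,t)$ move by mean curvature
when
\begin{equation}\label{e:flow}
\p_tf=\cH[f]:=g^{pq}(Df)\,\p_p\p_qf,\qquad
g_{pq}=\de_{pq}+\p_pf\cdot\p_qf.
\end{equation}
The velocity $u=\p_tf$ satisfies $H=(0,u)^\perp$, and it solves the linear
system
\begin{equation}\label{e:lin}
\p_tu=L_fu:=g^{pq}\p_p\p_qu+\big(dg^{pq}(Df)[Du]\big)\p_p\p_qf.
\end{equation}
If the graph of $G$ is minimal, then $(0,L_Gu)^\perp=J\big((0,u)^\perp\big)$. We
use this to pass between maps into $\R^m$ and normal fields. In the normal
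parametrization we also have (see \cite[Lemma 3.1]{XY})
\begin{equation}\label{e:B}
\Big(\frac d{dt}-\Delta\Big)|B|^2\le3|B|^4.
\end{equation}

Define a Jacobi field by
$$\Phi=-c_1^{-1}\la^{-3/2}X^\perp\ \text{ on }\la\Si,\qquad
\Phi=s^{-1/2}\nu_0\ \text{ on }\bC.$$
In each case $\Phi$ is asymptotic to $s^{-1/2}\nu_0$.

\begin{pro}\label{p:liou}
Let $V$ solve $\p_tV=JV$ for $t\le0$, either on $\Si$ with
$|V|\le C(1+s)^{-1/2}$, or on $\bC\setminus\{0\}$ with $|V|\le Cs^{-1/2}$. Then
$V$ is a constant multiple of $\Phi$.
\end{pro}

\begin{proof}
On $\Si$, interior estimates at the scale $1+s$ show that $W=\p_tV$ satisfies
$|\nabla^jW|\le C_j(1+s)^{-5/2-j}$. So $I(t)=\int|W|^2$ is bounded, and
$$I'=-2Q(W)\le0,\qquad I''=4\int|\p_tW|^2\ge0.$$
Such a function on $(-\infty,0]$ is constant. Hence $V$ is affine in $t$, and
being bounded it is static. Now apply Theorem \ref{t:jac}.

On $\bC$, let $s^\gamma\zeta(s,t)$ be the coefficient of $V$ along an
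eigenvector of $\cM$, where $\gamma\ge-\frac12$ is the larger exponent. Then
$$\p_t\zeta=\p_s^2\zeta+(3+2\gamma)s^{-1}\p_s\zeta,\qquad|\zeta|\le Cs^{-b},
\quad b=\gamma+\tfrac12.$$
If $b>0$, compare $\zeta$ on $t\ge t_1$ with the supersolution
$C(s^2+t-t_1)^{-b/2}+\epsilon(1+s^{-2-2\gamma})$. Letting $\epsilon\to0$ and
$t_1\to-\infty$ gives $\zeta=0$. If $b=0$, then $\zeta$ is a bounded ancient
solution of the heat equation on $\R^3\setminus\{0\}$. The singularity is
removable, so $\zeta$ is constant.
\end{proof}

\section{Confinable properties}

A \emph{model} is a map $G:\R^4\to\R^m$ whose graph is $X_0+\la R\Si$, where
$X_0=(x_0,y_0)$, $\la>0$, $R\in SO(4+m)$ and $|R-I|\le\ep_0$. We fix $\ep_0$ so
small that these sets are uniformly Lipschitz graphs and that $R\bC$ determines
$R\Si$ (Remark \ref{r:stab}). Let $\hat G$ be the map with graph $X_0+R\bC$, and
let $d=\la+|x-x_0|$. On the graph of $G$ the norm $|B|$ is comparable to
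$d^{-1}$, and $|D^jG|\le C_jd^{1-j}$ for $j\ge1$. At distance at least $\la$
from the vertex of the cone,
\begin{equation}\label{e:tail}
|D^j(G-\hat G)|\le C_j\la^{3/2}d^{-1/2-j}.
\end{equation}

Let $B_r$ be the closed ball of radius $r$ in $\R^4$, and set
$$\|\varphi\|=\sup_{B_1}\sum_{j=0}^4d^{j-1}|D^j\varphi|.$$
Changing $R$, $\log\la$ and $X_0$ by at most $\epsilon$, $\epsilon$ and
$\epsilon\la$ changes $G$ by $O(\epsilon)$ in this norm. We say that $f$ is
\emph{$\ep$-modelled} if $\|f-G\|\le\ep$ for some model with $R=I$ and
$\la+|X_0|\le\ep$.

\begin{lem}\label{l:ell}
There are $\ep_1>0$ and $C$ with the following property. If $f$ is
$\ep$-modelled with $\ep\le\ep_1$, and $|\cH[f]|\le d^{-1/2}$ on $B_1$, then
there is a model $G$ with $\la+|X_0|+|R-I|+\|f-G\|\le C\ep$ and
\begin{equation}\label{e:best}
|f-G|\le Cd^{5/4}\quad\text{on }B_1.
\end{equation}
\end{lem}

\begin{proof}
Translate and rescale so that the given model is $F$. The models near $F$ form a
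smooth manifold of finite dimension. It is immersed in $L^2(B_1)$, since Jacobi
fields are analytic. Let $G$ be the point nearest to $f$ on a small fixed piece
of it. The parameters of $G$ differ from those of $F$ by $O(\ep)$, and $f-G$ is
orthogonal in $L^2(B_1)$ to the tangent space at $G$. Scaling back, we have all
the assertions except \eqref{e:best}.

Suppose that \eqref{e:best} fails. Then there are $f_i$ and $G_i$ as above with
$\ep_i\to0$ such that $n_i=\max d^{-5/4}|f_i-G_i|\to\infty$. Let $\sigma_i$ be
the value of $d$ at a maximum point. Since $|f_i-G_i|\le d$, we have
$\sigma_i\to0$. The difference $\varphi=f_i-G_i$ satisfies
$$g^{pq}(Df_i)\p_p\p_q\varphi+\big(g^{pq}(Df_i)-g^{pq}(DG_i)\big)\p_p\p_qG_i
=\cH[f_i].$$
Regard this as a linear system for
$n_i^{-1}\sigma_i^{-5/4}\varphi(x_{0,i}+\sigma_ix)$, and assume that
$\la_i/\sigma_i\to\la\in[0,1]$. The coefficients converge to those of
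$L_{F_\la}$ and the right side tends to zero, locally uniformly, and away from
the origin if $\la=0$. By $W^{2,p}$ estimates a subsequence converges to a
nonzero Jacobi field bounded by $(\la+|x|)^{5/4}$.

If $\la=0$ this is impossible, because $\frac54$ is not an exponent. If $\la>0$,
Theorem \ref{t:jac} says that the limit is tangent to the manifold of models. It
is also orthogonal to that tangent space in $L^2(B_\la)$, so it vanishes. This
is again a contradiction.
\end{proof}

We call $G$ the \emph{best model} of $f$. From now on $\ep\le\ep_1$ is fixed and
small.

The initial data are built from the maps
\begin{equation}\label{e:data}
f^\de(x)=F_{\de^2}(x)+\de\,(\de^4+|x|^2)^{-1/4}\eta(x).
\end{equation}
Given $\Lambda>0$, we make the following assumption on a smooth $4$-dimensional
submanifold $M_0\subset\R^{4+m}$.

\begin{itemize}
\item[$(*)$] $M_0$ is closed and immersed, or it is an entire graph with
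gradient less than $\Lambda$ and bounded derivatives of every higher order. A
piece of $M_0$ is the graph of a map $f_0$ over $B_2$ with
$\|f_0-f^\de\|_{C^6(B_2)}<\de^3$, and $\sup|B|<\Lambda$ on the rest of $M_0$.
\end{itemize}

Let $M_t$, $0\le t<T$, be the maximal smooth flow, and let $f(\cdot,t)$ describe
the evolution of the distinguished piece. For entire graphs we mean the solution
of \eqref{e:flow} with bounded derivatives on compact time intervals. It
continues as long as $Df$ and $D^2f$ stay bounded.

Below $\de$ is small. The constants $C$ depend only on $m$ and $\Lambda$, and
$o(1)$ denotes a quantity that tends to zero with $\de$, uniformly in $M_0$ and
$t$. Let $\rho(x,t)=|B|^{-1}$, taken at the point of the graph over $x$. As
$\cH[F_{\de^2}]=0$, the map $f_0$ is $C\de$-modelled and
\begin{equation}\label{e:u0}
|D^ju(\cdot,0)|\le C\de\rho^{-1/2-j}\quad\text{on }B_1,\qquad j\le4.
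\end{equation}

We call a time $t_0<T$ \emph{controlled} if $t_0\le\de$ and, for all $t\le t_0$,
the map $f(\cdot,t)$ is defined on $B_1$, is $\ep$-modelled, and satisfies
$|u|\le\de^{1/2}\rho^{-1/2}$. We then put
$$\cA=\de+\max_{B_1\times[0,t_0]}\rho^{1/2}|u|\ \le\ 2\de^{1/2}.$$

\begin{lem}\label{l:basic}
Let $t_0$ be controlled and $t\le t_0$.

{\rm(a)} At the points that start off the graph over $B_{3/4}$ we have
$|B|\le C$. These points have moved by at most $C\de$, and their tangent planes
have turned by at most $C\de^{1/2}$.

{\rm(b)} Let $G$ be the best model of $f(\cdot,t)$. On $B_1$ we have
$C^{-1}d\le\rho\le Cd$, $|\p_t\rho^2|\le C$, $|D^jf|\le C\rho^{1-j}$ for
$1\le j\le5$, and
\begin{equation}\label{e:gain}
\sum_{j=0}^4d^{j-1}|D^j(f-G)|\le Cd^{1/20}.
\end{equation}

{\rm(c)} On $B_{1/2}$ we have $|D^ju|\le C\cA\rho^{-1/2-j}$ for $j\le2$, with
the corresponding H\"older bound for $D^2u$, and
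\begin{equation}\label{e:slow}
|\p_t\rho^{3/2}|\le C\cA.
\end{equation}
\end{lem}

\begin{proof}
Over $\frac14\le|x|\le1$ the curvature is bounded, since $f$ is $\ep$-modelled.
So the points that start over $|x|=\frac12$ stay over this annulus. Apply the
maximum principle to \eqref{e:B} on the part of the manifold outside them. It
gives $|B|\le C$ there for $t\le\de$. The standard interior derivative estimate
then gives $|\nabla B|\le Ct^{-1/2}$ at the points named in (a), and integration
in time proves (a). In particular $f$ extends to $B_{3/2}$, with $Df$ and $D^2f$
bounded outside $B_{1/2}$.

The definition of $\ep$-modelled gives $\rho\asymp d$ and the bounds on $D^jf$
for $j\le4$. By \eqref{e:flow} these imply $|\p_t\rho^2|\le C$. Thus $\rho$ is
comparable to $\rho(x,t)$ on the backward parabolic cylinder at $(x,t)$ of
radius a small multiple of $\rho(x,t)$, cut off at time $0$. On this cylinder we
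apply Schauder estimates to \eqref{e:flow} and \eqref{e:lin}, using $(*)$ and
\eqref{e:u0} if it reaches time $0$. They give the bounds on $D^5f$ and $D^ju$,
and \eqref{e:slow} follows from the latter. Finally \eqref{e:gain} follows by
interpolation between \eqref{e:best} and the bound on $D^5(f-G)$.
\end{proof}

Taking $x=0$ in \eqref{e:slow} shows that the best model at time $t$ satisfies
\begin{equation}\label{e:centre}
\la+|x_0|\le C(\de^3+t)^{2/3}.
\end{equation}

The weight $\rho^{-1/2}$ is that of $\Phi$, so Proposition \ref{p:liou} alone
cannot bound $\cA$. We have to follow the component of $u$ along $\Phi$. Let
$t_0>0$ be controlled, and let $G$ be the best model at time $t_0$. We keep its
cone $X_0+R\bC$ fixed for all $t\le t_0$, carry $s$ and $\nu_0$ over to it, and
regard $u$ as a function on it. Define
$$h(s,t)=s^{1/2}\cdot\big(\text{mean of }\langle(0,u),\nu_0\rangle
\text{ over the link of radius }s\big).$$
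Let $\chi$ be a cut-off function with $\chi=0$ on $[0,1]$ and $\chi=1$ on
$[2,\infty)$. Put
$$s_0(t)=(\la^{3/2}+t_0-t)^{2/3},\qquad
\tilde h=\chi(s/s_0)\big(1-\chi(8s)\big)h.$$
We view $\tilde h$ as a radial function on $\R^3$, and we let $\mathcal P_t$ be
the heat semigroup of $\R^3$.

\begin{lem}\label{l:avg}
We have $|\tilde h(\cdot,0)|\le C\de$ and, for $2\la\le s\le\frac18$,
$$\big|h(s,t_0)-\big(\mathcal P_{t_0}\tilde h(\cdot,0)\big)(s)\big|
\le C\cA\big(t_0^{1/40}+(\la/s)^{1/2}\big).$$
\end{lem}

\begin{proof}
Let $s_0(t)\le s\le\frac14$. By \eqref{e:slow} and the smallness of $\cA$, we
have $\rho\asymp s$ throughout $[t,t_0]$. The first assertion now follows from
\eqref{e:u0}. Combine \eqref{e:tail} and \eqref{e:gain} at time $t_0$ with the
time integral of the bounds on $Du$ and $D^2u$. At time $t$ this gives
$$|D(f-\hat G)|+s|D^2(f-\hat G)|\le C\big(s^{1/20}+(s_0/s)^{3/2}\big).$$
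Hence $(\p_t-L_{\hat G})u=(L_f-L_{\hat G})u$ is bounded by the right side times
$C\cA s^{-5/2}$.

On the cone $\nu_0$ is an eigenvector of the symmetric angular part of $J$, and
$$J(s^{-1/2}h\,\nu_0)=s^{-1/2}(\p_s^2h+2s^{-1}\p_sh)\,\nu_0.$$
Also $|h|+s|\p_sh|\le C\cA$ and $|\p_ts_0|/s_0\le s_0^{-2}$, which controls the
terms produced by the cut-off functions. Altogether, on all of $\R^3$,
$$|(\p_t-\Delta)\tilde h|\le C\cA\Big(s^{-2+1/20}
+\big(\la^{1/2}+(t_0-t)^{1/3}\big)s^{-5/2}\Big).$$
For $0<b<3$ we have $\mathcal P_\tau(s^{-b})\le C(s^2+\tau)^{-b/2}$. So the
error in Duhamel's formula is at most
$$C\cA\int_0^{t_0}\Big(\tau^{-39/40}+\la^{1/2}(s^2+\tau)^{-5/4}
+\tau^{-11/12}\Big)d\tau,$$
which proves the lemma.
\end{proof}

Now take flows satisfying $(*)$ with $\de_i\to0$, controlled times $t_i>0$, and
points $x_i\in B_1$ with $\sigma_i=\rho(x_i,t_i)\to0$. Let $\cA_i$, $h_i$ and
the best model $G_i$ belong to the time $t_i$. Rescale by
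\begin{align*}
\tilde f_i(x,t)&=\sigma_i^{-1}\big(f_i(x_{0,i}+\sigma_ix,\ t_i+\sigma_i^2t)
-y_{0,i}\big),\\
\tilde u_i(x,t)&=\cA_i^{-1}\sigma_i^{1/2}
u_i(x_{0,i}+\sigma_ix,\ t_i+\sigma_i^2t).
\end{align*}

\begin{lem}\label{l:blow}
Suppose that $t_i/\sigma_i^2\to\infty$ or that $\cA_i/\de_i\to\infty$. Along a
subsequence the graphs of $\tilde f_i(\cdot,0)$ converge to $\la R\Si$ for some
$\la>0$, or to $R\bC$. Moreover $\tilde u_i(\cdot,0)\to c\,\Phi$, where
\begin{equation}\label{e:c}
c=\lim_{s\to\infty}\lim_{i\to\infty}\cA_i^{-1}h_i(\sigma_is,t_i).
\end{equation}
The convergence is in $C^2$ on compact sets, away from the vertex in the case of
the cone, and the rescaled points $x_i$ stay in such a set.
\end{lem}

\begin{proof}
The statements about $\tilde f_i(\cdot,0)$ and $x_i$ follow from \eqref{e:gain}
and $\rho\asymp d$. By \eqref{e:slow} the rescaled function $\rho^{3/2}$ changes
at a rate $O(\sigma_i^{1/2})$, and
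$\p_t\tilde f_i=\cA_i\sigma_i^{1/2}\tilde u_i$. So the flows converge to a
static one. By Lemma \ref{l:basic}(c), a subsequence of $\tilde u_i$ converges
to a solution of $\p_tV=JV$ that obeys the bound in Proposition \ref{p:liou}.

If $t_i/\sigma_i^2\to\infty$, this solution is ancient. Otherwise we may assume
that $t_i/\sigma_i^2$ converges. The solution then has zero initial values, by
\eqref{e:u0} and $\cA_i/\de_i\to\infty$, and we extend it by zero to an ancient
solution. In both cases it equals $c\,\Phi$. Since $\Phi$ is asymptotic to
$s^{-1/2}\nu_0$, we get \eqref{e:c}.
\end{proof}

\begin{thm}\label{t:conf}
Assume $(*)$ with $\de$ small. Then every time $t<T$ with $t\le\de$ is
controlled. At such times $f(\cdot,t)$ is $o(1)$-modelled, its best model can be
written with $R=I+o(1)$, and on $B_1$
$$|u|\le C\de\rho^{-1/2},\qquad\Delta_f\le9+o(1).$$
\end{thm}

\begin{proof}
We first prove the estimates at controlled times. Suppose that
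$\cA_i/\de_i\to\infty$ for a sequence of flows with $\de_i\to0$. Let the maximum
in $\cA_i$ be attained at $(x_i,t_i)$, and put $\sigma_i=\rho(x_i,t_i)$. By
\eqref{e:u0} we have $t_i>0$. Lemma \ref{l:basic}(b) gives
$|\p_tu|\le C\rho^{-3}$. If $\sigma_i$ were bounded below along a subsequence,
this with \eqref{e:u0} and $t_i\le\de_i$ would give $\cA_i=O(\de_i)$. So
$\sigma_i\to0$ and Lemma \ref{l:blow} applies. At the rescaled point $x_i$ we
have $|\tilde u_i|\to1$, so $c\ne0$. But Lemma \ref{l:avg} gives
$$\cA_i^{-1}|h_i(\sigma_is,t_i)|\le C\big(\de_i/\cA_i+\de_i^{1/40}+s^{-1/2}\big)$$
for each large $s$ and all large $i$, so $c=0$. This contradiction proves
$\cA\le C\de$.

Next take any flows with $\de_i\to0$ and any controlled times $t_i$. By
\eqref{e:centre}, the bound on $u$ and Lemma \ref{l:basic}(b), the maps
$f_i(\cdot,t_i)$ converge to $F_0$ uniformly on $B_1$ and in $C^4$ away from the
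origin. The best models have $\la_i\to0$ and $X_{0,i}\to0$. Let $R$ be the limit
of a subsequence of $R_i$. By \eqref{e:best} the cones $R\bC$ and $\bC$ differ
by $O(|x|^{5/4})$, so they coincide. Then $R\Si=\Si$, and after replacing $R_i$
by $R_iR^{-1}$ we have $R_i\to I$. By \eqref{e:gain} near the origin, and by
convergence elsewhere, $\|f_i-G_i\|\to0$. This remains true when $R_i$ is
replaced by $I$. Hence $f$ is $o(1)$-modelled, and the slope bound follows from
$\Delta_F<9$.

Time $0$ is controlled, and for small $\de$ the two estimates in the definition
of a controlled time have been improved by a factor of at least two. On a
compact subinterval of $[0,T)$ the flow is smooth, so the scales $\la$ are
bounded below. A model for one time then serves for all times within a fixed
distance of it. So the controlled times are open and closed in
$[0,T)\cap[0,\de]$.
\end{proof}

\section{Curvature estimates}

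Put $c_0=6\,(2/3)^{5/2}$ and $\kappa=3c_0/(2c_1)$.

\begin{thm}\label{t:main}
Let $m\ge3$ and $\Lambda>0$. If $\de$ is sufficiently small, the flow of every
$M_0$ satisfying $(*)$ has the following properties.

{\rm(i)} The maximal time is $T=(1+o(1))\,\de^2/\kappa$, and for $0\le t<T$
$$\max_{M_t}|B|=(1+o(1))\big(\kappa\de\,(T-t)\big)^{-2/3}.$$

{\rm(ii)} The distinguished piece remains a graph over $B_1$ of slope at most
$9+o(1)$, and $|B|\le C$ on the rest of $M_t$. As $t\to T$, the maps
$f(\cdot,t)$ converge uniformly, and smoothly away from one point $x_*$.

{\rm(iii)} Let $X_*=(x_*,f(x_*,T))$. There is a rotation $R$ such that the
parabolic rescalings of the graph about $(X_*,T)$ converge to the static cone
$R\bC$ with multiplicity one, smoothly away from the vertex. The map
$f(\cdot,T)$ differs by $O(|x-x_*|^{5/4})$ from the map with graph $X_*+R\bC$.

{\rm(iv)} For suitable points $X_t\to X_*$, the graph at time $t$, translated by
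$-X_t$ and dilated by $\max|B|$, converges smoothly on compact sets to $R\Si$ as
$t\to T$.
\end{thm}

We draw two consequences before giving the proof.

\begin{cor}\label{c:graph}
Let $m\ge3$ and $\epsilon>0$. Among the smooth maps $\R^4\to\R^m$ with bounded
derivatives of every positive order there is a nonempty set, open for the
uniform $C^6$ distance, with the following property. The flow of each member
stays an entire graph with $\Delta_f<9+\epsilon$ up to a finite time $T$, and at
that time it develops the singularity of Theorem \ref{t:main}.
\end{cor}

\begin{proof}
Use a fixed cut-off function to join $f^\de$ on $B_2$ to $F_0$ outside $B_3$.
The resulting map, and all maps close enough to it, satisfy $(*)$ with a fixed
$\Lambda$ and have slope at most $9+o(1)$. Outside $B_1$ the slope changes by
$O(\de^{1/2})$, by Lemma \ref{l:basic}(a).
\end{proof}

\begin{cor}\label{c:closed}
Let $M\subset\R^{4+m}$ be a closed embedded $4$-manifold, $m\ge3$. An isotopy
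supported in an arbitrarily small ball takes $M$ to a submanifold $M'$ with the
following property. The flow of every smooth submanifold $C^6$ close to $M'$
stays embedded up to its first singular time. At that time it has exactly one
singular point, which is of Type II and has a Lawson--Osserman cone as its
unique tangent flow.
\end{cor}

\begin{proof}
Flatten $M$ near a point and dilate, so that it meets a large ball in a flat
disc. Replace part of the disc by the graph of a compactly supported map that
equals $F_0$ on $B_3$ and is smooth away from the origin. Then insert $f^\de$ as
before. The result is isotopic to $M$ through graphs, and it satisfies $(*)$
with $\Lambda$ independent of $\de$. Condition $(*)$ is open. For small $\de$,
Lemma \ref{l:basic}(a) and Theorem \ref{t:conf} keep the flow embedded and keep
the rest of it away from $X_*$.
\end{proof}

\begin{rem}
Products with $\R^{n-4}$ give singular flows of slope below $9+\epsilon$ for
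every $n\ge4$, but we prove stability only for $n=4$. We do not decide whether
$9$ is the least slope at which a singularity can form, and we do not describe
the flow after time $T$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{t:main}]
For controlled $t$ let $\ell(t)=\min_{B_1}\rho(\cdot,t)^{3/2}$. By
\eqref{e:centre} and Lemma \ref{l:basic}(a) the minimum is attained near the
origin and $\ell=(\max_{M_t}|B|)^{-3/2}$. We have $\ell(0)=(1+o(1))\de^3$. By
\eqref{e:slow} and Theorem \ref{t:conf}, $\ell$ is Lipschitz with constant
$C\de$. We claim that
\begin{equation}\label{e:law}
\ell'(t)=-(\kappa+o(1))\,\de
\end{equation}
at every controlled time $t\ge\de^3$ at which $\ell$ is differentiable.

Take flows with $\de_i\to0$ and such times $t_i$, and let $x_i$ minimize
$\rho(\cdot,t_i)$. It is enough to prove \eqref{e:law} along a subsequence. By
\eqref{e:centre},
\begin{equation}\label{e:sep}
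\de_i^2+\sigma_i+|x_{0,i}|+s_0(0)\le Ct_i^{2/3}=o(\sqrt{t_i}).
\end{equation}
So Lemma \ref{l:blow} applies. Since $\de_i\le\cA_i\le C\de_i$, we may use
$\de_i$ in place of $\cA_i$ there. The rescaled graphs have $\max|B|=1$, and
$R_i\to I$, so their limit is $\Si$.

We compute $c$. Where $|x|$ is comparable to $\sqrt{t_i}$, it follows from
$(*)$, \eqref{e:data} and \eqref{e:sep} that
$$\de_i^{-1}u_i(\cdot,0)=L_{F_0}\big(r^{-1/2}\eta\big)+o(r^{-1/2}).$$
The normal part of $(0,r^{-1/2}\eta)$ on $\bC$ is $(2/3)^{5/2}s^{3/2}\nu_0$, and
$J(s^{3/2}\nu_0)=6s^{-1/2}\nu_0$. Using \eqref{e:sep} and $R_i\to I$ once more,
we get
$$\de_i^{-1}\tilde h_i(\sqrt{t_i}\,s,0)\to c_0\qquad\text{for every }s>0.$$
These functions are uniformly bounded and $\sigma_i/\sqrt{t_i}\to0$. By
dominated convergence,
$\de_i^{-1}\big(\mathcal P_{t_i}\tilde h_i(\cdot,0)\big)(\sigma_is)\to c_0$ for
each fixed $s$. Lemma \ref{l:avg} and \eqref{e:c} now give $c=c_0$.

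We have $\ell_i'(t_i)=\p_t\rho^{3/2}(x_i,t_i)$. By scaling, this is $\de_i$
times the first variation of $|B|^{-3/2}$ at $\tilde f_i(\cdot,0)$ in the
direction $\tilde u_i(\cdot,0)$, taken at the rescaled point $x_i$. These points
converge to a point $x$ at which $|B_\Si|$ attains its maximum $1$. The limiting
direction $c_0\Phi=-(c_0/c_1)X^\perp$ is the velocity of the family $\la\Si$ at
$\la=1$ with $d\la/dt=-c_0/c_1$. Over $x$ we have
$|B_{\la\Si}|^{-3/2}=\la^{3/2}|B_\Si|^{-3/2}(x/\la)$, and the second factor is
stationary at $\la=1$. So $\de_i^{-1}\ell_i'(t_i)\to-\frac32c_0/c_1=-\kappa$,
which proves \eqref{e:law}.

Since $\ell>0$, the time $\de$ cannot be controlled. By Theorem \ref{t:conf} we
have $T\le\de$, and all times $t<T$ are controlled. In the case of an entire
graph the slope stays bounded. So in both cases the maximality of $T$ forces
$\ell(t)\to0$ as $t\to T$. On $[0,\de^3]$ the function $\ell$ changes by
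$O(\de^4)$, and integration of \eqref{e:law} gives (i).

From here on constants may depend on $\de$. Let $\la_t$, $X_t=(x_t,y_t)$ and
$R_t$ be the parameters of the best model at time $t$. By (i),
$\la_t\asymp(T-t)^{2/3}$. For $t<t'<T$, \eqref{e:slow} gives
$$|x_t-x_{t'}|\le C\rho(x_t,t')\le C(T-t)^{2/3}.$$
So $x_t$ converges to a point $x_*$. Since $|u|\le C(T-t)^{-1/3}$, the maps
$f(\cdot,t)$ converge uniformly, and
\begin{equation}\label{e:last}
\la_t+|X_t-X_*|\le C(T-t)^{2/3}.
\end{equation}
Away from $x_*$ the function $\rho$ is bounded below, so the convergence is
smooth there. With Theorem \ref{t:conf} and Lemma \ref{l:basic}(a) this proves
(ii).

Let $R$ be a limit point of $R_t$ as $t\to T$. Passing to the limit in
\eqref{e:best} gives the last statement of (iii). That statement determines
$R\bC$, and hence $R\Si$. Thus $R_t\bC\to R\bC$ and $R_t\Si\to R\Si$. The right
side of \eqref{e:last} is $o(\sqrt{T-t})$, so \eqref{e:best} and \eqref{e:tail}
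show that the parabolic rescalings converge to $R\bC$ as Lipschitz graphs. At
the scale $\la_t$, \eqref{e:gain} shows that the graphs converge to $R\Si$ and
that $\la_t\max|B|\to1$. In both cases interior estimates make the convergence
smooth wherever the limit is smooth. This proves (iii) and (iv).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} S. Brendle and N. Kapouleas, \emph{Gluing Eguchi--Hanson metrics
and a question of Page}, Comm. Pure Appl. Math. \textbf{70} (2017).

\bibitem{CCMS} O. Chodosh, K. Choi, C. Mantoulidis and F. Schulze, \emph{Mean
curvature flow with generic initial data}, Invent. Math. \textbf{237} (2024).

\bibitem{CM1} T. H. Colding and W. P. Minicozzi II, \emph{Generic mean curvature
flow I; generic singularities}, Ann. of Math. \textbf{175} (2012).

\bibitem{CM2} T. H. Colding and W. P. Minicozzi II, \emph{Complexity of
parabolic systems}, Publ. Math. IH\'ES \textbf{132} (2020).

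\bibitem{DZ} Q. Ding and L. Zhang, \emph{Integrability of Lawson--Osserman cone
and its applications}, arXiv:2605.24916.

\bibitem{DY} W. Ding and Y. Yuan, \emph{Resolving the singularities of the
minimal Hopf cones}, J. Partial Differential Equations \textbf{19} (2006).

\bibitem{EH1} K. Ecker and G. Huisken, \emph{Mean curvature evolution of entire
graphs}, Ann. of Math. \textbf{130} (1989).

\bibitem{EH2} K. Ecker and G. Huisken, \emph{Interior estimates for
hypersurfaces moving by mean curvature}, Invent. Math. \textbf{105} (1991).

\bibitem{ES} N. Edelen and L. Spolaor, \emph{Regularity of minimal surfaces near
quadratic cones}, Ann. of Math. \textbf{198} (2023).

\bibitem{JXY} J. Jost, Y. L. Xin and L. Yang, \emph{The Gauss image of entire
graphs of higher codimension and Bernstein type theorems}, Calc. Var. Partial
Differential Equations \textbf{47} (2013).

\bibitem{LO} H. B. Lawson and R. Osserman, \emph{Non-existence, non-uniqueness
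and irregularity of solutions to the minimal surface system}, Acta Math.
\textbf{139} (1977).

\bibitem{N} A. Neves, \emph{Finite time singularities for Lagrangian mean
curvature flow}, Ann. of Math. \textbf{177} (2013).

\bibitem{St} M. Stolarski, \emph{Existence of mean curvature flow singularities
with bounded mean curvature}, Duke Math. J. \textbf{172} (2023).

\bibitem{SS} M. Stolarski and W.-B. Su, \emph{Finite-time singularities of
Lagrangian mean curvature flow with quantitatively precise dynamics},
arXiv:2607.03152.

\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Generic neck pinch singularities along 2D
Lagrangian mean curvature flow}, arXiv:2602.15771.

\bibitem{TW} M.-P. Tsui and M.-T. Wang, \emph{Mean curvature flows and isotopy
of maps between spheres}, Comm. Pure Appl. Math. \textbf{57} (2004).

\bibitem{V} J. J. L. Vel\'azquez, \emph{Curvature blow-up in perturbations of
minimal cones evolving by mean curvature flow}, Ann. Scuola Norm. Sup. Pisa Cl.
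Sci. \textbf{21} (1994).

\bibitem{W} M.-T. Wang, \emph{Long-time existence and convergence of graphic
mean curvature flow in arbitrary codimension}, Invent. Math. \textbf{148}
(2002).

\bibitem{XY} Y. L. Xin and L. Yang, \emph{Mean curvature flow via convex
functions on Grassmannian manifolds}, arXiv preprint (2008).

\bibitem{Z} J. J. Zhu, \emph{On the entropy of closed hypersurfaces and singular
self-shrinkers}, J. Differential Geom. \textbf{114} (2020).

\end{thebibliography}
\end{document}
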